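\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}\newcommand\K{\mathbb K}
\newcommand\cE{\mathcal E}\newcommand\cP{\mathcal P}\newcommand\cC{\mathcal C}
\newcommand\bk{\mathbf k}\newcommand\la{\lambda}\newcommand\om{\omega}
\newcommand\ip[2]{\langle #1,#2\rangle}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ass}[theo]{Assumption}

\begin{document}

\title{Partial transparency and the lifetime of phonon packets
in the Fermi--Pasta--Ulam--Tsingou chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Fermi--Pasta--Ulam--Tsingou chain in thermal equilibrium at a
small temperature $\la$, in the thermodynamic limit. Energies of packets of
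normal modes are known to be nearly conserved up to times $\la^{-1}$, while
kinetic theory predicts a lifetime $\la^{-2}$. For the quartic chain we prove
conservation up to times $\la^{-2}|\log\la|^{-4}$, for every packet and even
for a single mode. We also show that the mean square change of a packet grows
at exactly the rate given by the linearized phonon Boltzmann equation, up to
the kinetic time divided by a power of $|\log\la|$. Thus the exponent $2$ is
sharp. In the presence of a cubic term we obtain the exponent $3/2$. The proof
iterates a singular localization near resonances, and rests on the vanishing
of the interaction coefficients at the degenerate ones.
\end{abstract}

{\bf Keywords}: FPUT chain, thermodynamic limit, transparency condition,
singular localization, phonon Boltzmann equation.

\tableofcontents

\section{Introduction}

We consider the long time behavior of the chain of oscillators
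\begin{equation}\label{fpu}
\left\{\begin{aligned}
&\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=V'(r_x)-V'(r_{x-1}),\qquad x\in\Z/N\Z,\\
&V(r)=\tfrac12r^2+\tfrac13\alpha\sqrt\la\,r^3+\tfrac14\la r^4 .
\end{aligned}\right.
\end{equation}
The initial data are distributed according to the invariant Gibbs measure
\[
d\mu=Z^{-1}\prod_x e^{-p_x^2/2-V(r_x)}\,dr_x\,dp_x .
\]
A chain with potential $r^2/2+ar^3/3+br^4/4$ at temperature $T$ takes this
form after rescaling, with $\la=bT$ and $\alpha=a/\sqrt b$. The case
$\alpha=0$ is the quartic chain, or $\beta$-chain. We are interested in
estimates that remain valid as $N\to\infty$ with $\la$ small and fixed.

\subsection{Setting and background}

Fermi, Pasta, Ulam and Tsingou \cite{FPU} observed that the normal modes of
such a chain exchange energy very slowly. A basic question is how long this
lasts at a fixed positive energy per particle. Kinetic theory
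\cite{Per,LS1} predicts the time scale $\la^{-2}$, called the kinetic time;
see \cite{BP} for numerical studies.

The best rigorous bounds that we know in this regime stop at the square root
of the kinetic time. Maiocchi, Bambusi and Carati \cite{MBC} proved that the
energies of smooth packets of modes stay correlated with their initial values
for times of order $\la^{-1}$. Grava, Maspero, Mazzuca and Ponno \cite{GMMP}
showed that the Toda integrals are adiabatic invariants on essentially the
same scale. (Both papers fix the total length of the chain, whereas $\mu$
fixes the pressure.)

The kinetic time has been reached for nonlinear Schr\"odinger equations in
higher dimensions, by Lukkarinen and Spohn \cite{LS2} in equilibrium and by
Deng and Hani \cite{DH} out of equilibrium. Dimension one is more resonant.
The one-dimensional derivations of Vassilev \cite{Vas} and, for a reduced
$\beta$-chain, of Wu \cite{Wu} allow data out of equilibrium, but the
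nonlinearity vanishes as a power of the size of the system, and they stop at
a fixed power, less than one, of the kinetic time.

In this paper we close the gap between $\la^{-1}$ and $\la^{-2}$ for the
quartic chain, up to logarithms. We also go beyond $\la^{-1}$ for the general
chain. The method resembles that of Lu and Zhang \cite{LZ} in
geometric optics, which consists in cutting out a neighborhood of the resonances
whose width depends on the small parameter, performing a normal form outside,
and using a partial vanishing of the interaction coefficients inside.

Several ingredients have precedents. Invariance of the measure is used
to control remainders in \cite{CM,MBC,LS2}. Resolvent expansions graded by
polynomial degree are standard for stochastic particle systems \cite{LQSY},
and orthogonal polynomials for a quartic weight were used for a noisy chain in
\cite{BGJS}. Our weighted estimates are in the spirit of Kato's theory of
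smooth perturbations \cite{Kato}. What is new is that, for the deterministic
chain, each step of the normal form obeys an operator bound which is small
almost up to the kinetic time. No analysis of Feynman diagrams is needed.

\subsection{Assumptions and main results}

\subsubsection{The parameters}

\begin{ass}\label{ass}
The number $\alpha$ is fixed with $|\alpha|<2$, and $0<\la\le\la_0$ with
$\la_0=\la_0(\alpha)$ sufficiently small. We write $\ell=\log(1/\la)$.
\end{ass}

The condition on $\alpha$ says that $0$ is the only critical point of $V$. We
write $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and the scalar product of
$L^2(\mu)$. For an observable $F$, we write $F(t)$ for its composition with
the flow of \eqref{fpu}.

\subsubsection{Modes and packets}

It is convenient to count wave numbers modulo $4\pi$. Set
\[
\K=\tfrac{2\pi}N\Z\big/4\pi\Z,\qquad \om(k)=2\sin(k/2),\qquad
\bar r=\int r_0\,d\mu,\qquad c=\|r_0-\bar r\|^{-1}.
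\]
The number $c=1+O(\la)$ is the usual renormalized speed of sound \cite{ACM}.
The normal modes are
\[
u_k=\frac1{\sqrt{2N}}\sum_xe^{ikx}\big(c(r_x-\bar r)+e^{-ik/2}p_x\big),
\qquad k\in\K .
\]
They satisfy $\|u_k\|=1$ and $u_{-k}=\overline{u_k}$. Hence the physical
phonons are labelled by $0<k<2\pi$, and $|u_k|^2$ is the energy of the mode
$k$. To a real even function $\nu$ on $\K$ we associate the packet
\[
\cE_\nu=\frac12\sum_{k\in\K}\nu(k)\big(|u_k|^2-1\big),\qquad
|\nu|_2^2=\frac12\sum_{k\in\K}\nu(k)^2 .
\]
We will see that $\|\cE_\nu\|=(1+O(\sqrt\la))|\nu|_2$.

\subsubsection{Main results}

\begin{theo}\label{th1}
Let $\alpha=0$. There is an absolute constant $C$ such that, for all
$N\ge\la^{-2}$, all $t\ge1$, all $\nu$ and all $k\in\K$,
\begin{align}
\|\cE_\nu(t)-\cE_\nu(0)\|^2&\le
 C\big(\la^2t\,\ell^2+\la^4t^2\ell^8\big)\,|\nu|_2^2,\label{main1}\\
\|u_k(t)-e^{-ic\om(k)t}u_k(0)\|^2&\le
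 C\big(\la^2t\,\ell^2+\la^4t^2\ell^8\big).\label{main2}
\end{align}
\end{theo}

So the normalized autocorrelation of every packet tends to $1$ when
$t=o(\la^{-2}\ell^{-4})$. No regularity of $\nu$ is required. By
\eqref{main2} and translation invariance, on the same times the solution is
close in mean square, at each site, to the solution of the harmonic chain with
speed $c$ and the same data.

\begin{theo}\label{th2}
Let $|\alpha|<2$ and let $\nu$ be a fixed smooth even function on
$\R/4\pi\Z$. There is $C=C(\alpha,\nu)$ such that, for all $N\ge\la^{-1}$ and
all $t\ge0$,
\[
\|\cE_\nu(t)-\cE_\nu(0)\|^2\le CN\big(\la+\la^3t^2\ell^7\big).
\]
\end{theo}

As an application of the method, Theorem \ref{th3} shows that for $\alpha=0$
and $1\ll t\ll\la^{-2}\ell^{-10}$,
\[
\|\cE_\nu(t)-\cE_\nu(0)\|^2=N\la^2t\,\big(\mathcal D(\nu)+o(1)\big).
\]
Here $\mathcal D$ is the Dirichlet form of the linearized phonon collision
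operator, and $\mathcal D(\nu)>0$ for nonconstant $\nu$. Hence \eqref{main1}
is sharp up to logarithms.

\begin{rem}
The results concern fluctuations in equilibrium. We do not derive the kinetic
equation at times comparable to $\la^{-2}$. We do not expect the exponent
$3/2$ in Theorem \ref{th2} to be optimal.
\end{rem}

\subsection{Structure of the paper}

Section \ref{s2} explains the role of transparency, and Section \ref{s3}
contains the estimates near resonances. In Section \ref{s4} we write the
dynamics as a perturbation of a diagonal one. Theorems \ref{th1} and \ref{th2}
are proved in Sections \ref{s5} and \ref{s6}. The kinetic rate is derived in
Section \ref{s7}.

We write $A\lesssim B$ for $A\le CB$ with $C$ independent of $\la,N,t$ and of
the localization width $h$. In Sections \ref{s6} and \ref{s7}, $C$ may depend
on $\nu$. The sign $\equiv$ means congruence of wave numbers modulo $2\pi$.
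For $\bk=(k_1,\dots,k_j)\in\K^j$ we set $\om(\bk)=\sum_i\om(k_i)$, and
$\bk\equiv q$ means $\sum_ik_i\equiv q$. We often use the angles
$\theta_i=k_i/2\in\R/2\pi\Z$.

\section{Transparency conditions and resonances}\label{s2}

\subsection{Partial transparency}

This subsection is informal and is not used in the proofs. A normal form
divides an interaction coefficient by a phase. The strong transparency
condition of Joly, M\'etivier and Rauch \cite{JMR} asks that the quotient be
bounded. In \cite{LZ} the coefficient is only bounded by a power $a<1$ of the
phase. The region where the phase is less than $h$ then contributes $O(h^a)$,
the normal form outside it has size $O(h^{a-1})$, and $h$ is chosen in terms
of the small parameter.

In the chain, the coefficients do not vanish at generic resonances. However,
we measure them in $L^2(\mu)$, and a nondegenerate phase is less than $h$ on a
set of measure about $h$. This has the same effect as $a=1/2$. One step of
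normal form should therefore cost $\la h^{-1/2}$, which is small as long as
$h\gg\la^2$.

This count fails at degenerate resonances. They occur when several long waves
travel together, or when a mode meets the conjugate of a nearby mode. At these
points the coefficients do vanish, and Lemma \ref{sums} shows that they vanish
enough.

\subsection{Four-phonon resonances}

For $\varphi\in\{0,\pi\}$ let
$\cC_\varphi=\{\theta\in(\R/2\pi\Z)^4:\sum\theta_i=\varphi\}$, with the
measure $d\theta=d\theta_1d\theta_2d\theta_3$. Set
$\cC=\cC_0\cup\cC_\pi$ and $\Omega=2\sum\sin\theta_i$.

\begin{lem}\label{four}
On $\cC_0$,
\begin{equation}\label{prod}
|\Omega|=8\,\Big|\sin\frac{\theta_1+\theta_2}2\,
\sin\frac{\theta_2+\theta_3}2\,\sin\frac{\theta_1+\theta_3}2\Big| .
\end{equation}
On $\cC_\pi$, zero is a regular value of $\Omega$. For $0<\varepsilon\le1$,
the set $\{\theta\in\cC:|\Omega|\le\varepsilon\}$ has measure
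$O(\varepsilon\log^2(2/\varepsilon))$.
\end{lem}

\begin{proof}
Formula \eqref{prod} is a trigonometric identity. At a critical point on
$\cC_\pi$ all the $\cos\theta_i$ are equal, so $\theta_i=\pm\theta$. If the
four signs agree, then $4\theta=\pi$ modulo $2\pi$ and
$|\Omega|=8|\sin\theta|\ne0$. If exactly three agree, then $2\theta=\pi$ and
$|\Omega|=4$. Two signs of each kind are incompatible with $\sum\theta_i=\pi$.
The last statement follows, since the three sums in \eqref{prod} are
independent and uniformly distributed.
\end{proof}

\section{Sums over nearly resonant modes}\label{s3}

From now on we assume
\begin{equation}\label{hN}
\la^2\le h\le1,\qquad N\ge1/h .
\end{equation}
In particular $\log(2/h)\lesssim\ell$. For $q\in\frac{2\pi}N\Z$ and $E\in\R$,
define
\[
S_j(q,E)=\frac1{N^{j-1}}\sum_{\bk\in\K^j,\ \bk\equiv q}\frac1{h+|\om(\bk)-E|},
\qquad
S_2'(q,E)=\frac1N\sum_{\bk\in\K^2,\ \bk\equiv q}
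\frac{\om(\bk)^2}{h+|\om(\bk)-E|}.
\]
By \eqref{hN}, the quantity $h+|\om(\bk)-E|$ changes by a bounded factor when
$\bk$ moves by $O(1/N)$. Hence $S_j$ is bounded by a constant times the sum of
the corresponding integrals over $\{\sum\theta_i=\varphi\}$, for
$\varphi=q/2$ and $\varphi=q/2+\pi$.

\begin{lem}\label{sums}
Uniformly in $q$, in $E$ and in $k\equiv q$,
\begin{align}
S_2(q,E)\,S_2'(q,E)&\lesssim h^{-1},\label{Sa}\\
\frac{\om(k)^2}{h+|\om(k)-E|}\,S_2(q,E)&\lesssim \ell\,h^{-1},\label{Sb}\\
\om(q)^2\,S_3(q,E)&\lesssim\ell^2 .\label{Sc}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: pairs.} If $\theta_1+\theta_2=\varphi$, then
$\om(\bk)=\pm m\cos\delta$ with $m=4|\sin(\varphi/2)|$ and
$\delta=\theta_1-\varphi/2$. So we must estimate
\[
I=\int_0^{2\pi}\frac{d\delta}{h+|m\cos\delta-E|}.
\]
Let $\Delta=|m-|E||$. For $m>0$ and $\varepsilon>0$,
\begin{equation}\label{level}
\big|\{\delta:|m\cos\delta-E|\le\varepsilon\}\big|
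\lesssim\varepsilon\,\big(m(\varepsilon+\Delta)\big)^{-1/2}.
\end{equation}
If $\varepsilon\ge\Delta/2$, this is the usual bound $(\varepsilon/m)^{1/2}$.
Otherwise $|m\sin\delta|\ge(m\Delta/2)^{1/2}$ on the set, which also gives
\eqref{level}.

Summing over dyadic $\varepsilon\ge h$ yields $I\lesssim(mh)^{-1/2}$. We also
have $I\lesssim1/h$, and $I\lesssim1/(h+|E|)$ when $|E|\ge2m$. Therefore
\[
S_2(q,E)\lesssim\big(h(h+|E|)\big)^{-1/2}.
\]
If $|E|\ge8$, both $S_2$ and $S_2'$ are bounded. If $|E|\le8$, the inequality
$\om(\bk)^2\le2(\om(\bk)-E)^2+2E^2$ gives $S_2'\lesssim1+E^2S_2$. This proves
\eqref{Sa}.

For either value of $\varphi$ we have
$|\om(k)|=m|\cos(\varphi/2)|\le m-m^3/32$. We may thus assume $m>0$, and
\[
|\om(k)-E|+\Delta\ge m^3/32 .
\]
If $|\om(k)-E|\ge m^3/64$, the contribution of $\varphi$ to \eqref{Sb} is
$\lesssim m^2(h+m^3)^{-1}(mh)^{-1/2}\lesssim1/h$. If $\Delta\ge m^3/64$, then
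\eqref{level} gives $I\lesssim\ell m^{-2}$, and the contribution is
$\lesssim\ell/h$. This proves \eqref{Sb}.

\emph{Step 2: triples.} Let $\sigma=|\sin\varphi|=|\om(q)|/2$, which we may
assume positive. Put $\theta_1=y+\delta$ and $\theta_2=y-\delta$. Then
$\om(\bk)/2=\Phi:=2\sin y\cos\delta+\sin(\varphi-2y)$. We claim that
\begin{equation}\label{osc}
\Big|\iint e^{is\Phi}\,dy\,d\delta\Big|\lesssim\frac1{s\sigma^2},\qquad s\ge1 .
\end{equation}
We use van der Corput's lemma \cite[Ch.~VIII]{Stein}: if
$|\Psi^{(j)}|\ge\varepsilon$ on an interval, where $j=2$, or $j=1$ and $\Psi'$
is monotone, then
$|\int e^{is\Psi}f|\lesssim(s\varepsilon)^{-1/j}(\sup|f|+\int|f'|)$.

The integral in $\delta$ is a Bessel function of $X=2s|\sin y|$. For $X\ge1$
it equals $\sum_\pm e^{\pm iX}f_\pm(X)$, with
$|f_\pm|+X|f_\pm'|\lesssim X^{-1/2}$. The set $X\le1$ has measure $O(1/s)$. On
its complement we have integrals in $y$ with the phases
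$\Psi=\pm2\sin y+\sin\zeta$, where $\zeta=\varphi-2y$. Their derivatives are
\[
\Psi'=\pm2\cos y-2\cos\zeta,\qquad\Psi''=\mp2\sin y-4\sin\zeta .
\]
These are trigonometric polynomials of degree two. So the regions below split
into boundedly many intervals on which the lemma applies.

Where $|\sin y|\le\sigma/4$, we have $|\sin\zeta|\ge\sigma/2$ and thus
$|\Psi'|\ge\sigma^2/8$. This region contributes $O(s^{-1}\sigma^{-2})$.

Where $|\sin y|\ge\sigma/4$, the amplitude and its variation are
$O((s\sigma)^{-1/2})$. Let $\varepsilon=|\Psi'|+|\Psi''|$ at some point. Then
both $\sin^2y-\sin^2\zeta$ and $\sin^2y-4\sin^2\zeta$ are $O(\varepsilon)$.
Hence $\sigma\le|\sin\zeta|+2|\sin y|\lesssim\sqrt\varepsilon$, that is,
$|\Psi'|+|\Psi''|\gtrsim\sigma^2$. This region contributes
$O((s\sigma)^{-1/2}(s\sigma^2)^{-1/2})$, and \eqref{osc} follows.

Majorizing the indicator of an interval by a Fej\'er kernel, we deduce that
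\[
\big|\{|2\Phi-E|\le\varepsilon\}\big|
\lesssim\varepsilon\int_0^{1/\varepsilon}\Big|\iint e^{is\Phi}\Big|\,ds
\lesssim\sigma^{-2}\varepsilon\log(2/\varepsilon),\qquad0<\varepsilon\le1 .
\]
Summing over dyadic $\varepsilon\in[h,1]$ gives \eqref{Sc}.
\end{proof}

\section{The Liouville operator and its diagonalization}\label{s4}

\subsection{Perturbed system}

The maps $F\mapsto F(t)$ form a strongly continuous unitary group $e^{tL}$ on
$L^2(\mu)$. Polynomials belong to the domain of $L$. Let $\cP_n$ be the space
of polynomials of degree at most $n$. Set $b_x=\partial_{p_x}$,
$d_x=\partial_{r_x}$ and $Db_x=b_{x+1}-b_x$. Since $b_x+b_x^*=p_x$ and
$d_x+d_x^*=V'(r_x)$, on polynomials we have
\[
L=\sum_x\big((Db_x)^*d_x-d_x^*Db_x\big).
\]

Let $P_n$ be the orthonormal polynomials, with positive leading coefficients,
for the probability density proportional to $e^{-V(r)}$. Define the operator
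$a$ by $aP_n=\sqrt n\,P_{n-1}$, and let $a_x$ be its copy at the site $x$.
Then $a_x$ and $b_x$ satisfy the canonical commutation relations, with vacuum
the constant function $1$. The space $\cP_n$ is the subspace on which
$\sum_x(a_x^*a_x+b_x^*b_x)\le n$. We now compare $d=\partial_r$ with $a$,
using identities that go back to Freud \cite{Fr}.

\begin{lem}\label{site}
We have $c=1+O(\la)$ and
\[
d=c\,a+\alpha\sqrt\la\,a^2+\la\rho ,
\]
where $\rho P_0=0$ and $\rho P_n$ is a combination of $P_{n-1},P_{n-2},P_{n-3}$.
For $n\le\la^{-1/2}$ the three coefficients are $O(n^{3/2})$, and that of
$P_{n-2}$ is $O(\sqrt\la\,n^2)$. If $\alpha=0$, then
\[
\rho=\tfrac32\,a^*a^2+a^3+\la\rho',
\]
where $\rho'$ has the same form, with coefficients $O(n^{5/2})$.
\end{lem}

\begin{proof}
Write $rP_n=\gamma_{n+1}P_{n+1}+\beta_nP_n+\gamma_nP_{n-1}$, with
$\gamma_0=0$, and let $X_{j,n}=\ip{P_j}{XP_n}$. Integration by parts gives
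$(rV')_{n,n}=2n+1$. Since $rV'\ge(1-\alpha^2/4)r^2$, we get
$\gamma_n^2+\beta_n^2+\gamma_{n+1}^2\lesssim n+1$.

The operator $d$ lowers the degree, and $d+d^*=V'$. Hence $(V')_{n,n}=0$, and
$d_{j,n}=(V')_{j,n}$ for $j<n$. The first identity gives
$\beta_n=O(\sqrt\la(n+1))$. Comparing leading coefficients gives
$d_{n-1,n}=n/\gamma_n$. The nonzero entries of $d$ are therefore
\begin{align*}
d_{n-1,n}&=n/\gamma_n
 =\gamma_n+\alpha\sqrt\la\,\gamma_n(\beta_{n-1}+\beta_n)+\la(r^3)_{n-1,n},\\
d_{n-2,n}&=\gamma_n\gamma_{n-1}
 \big(\alpha\sqrt\la+\la(\beta_n+\beta_{n-1}+\beta_{n-2})\big),\\
d_{n-3,n}&=\la\,\gamma_n\gamma_{n-1}\gamma_{n-2}.
\end{align*}
The first line shows that $\gamma_n=\sqrt n\,(1+O(\la n))$. As $c=1/\gamma_1$,
the first assertions follow.

If $\alpha=0$, then $\beta_n=0$, and the first line reads
\[
n/\gamma_n^2=1+\la(\gamma_{n-1}^2+\gamma_n^2+\gamma_{n+1}^2)
=1+3\la n+O(\la^2n^2).
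\]
Thus $d_{n-1,n}-c\sqrt n=\frac32\la(n-1)\sqrt n+O(\la^2n^{5/2})$. Together
with the third line, this gives the last assertion.
\end{proof}

For an operator $X$ in one variable, put $K[X]=\sum_x(Db_x)^*X_x$. We
abbreviate
\[
K_1=K[a^2],\qquad K_2=K[a^*a^2],\qquad K_3=K[a^3],\qquad
L[X]=K[X]-K[X]^*.
\]
Then $L=L_0+B$, where $L_0=cL[a]$ and
\begin{equation}\label{B}
B=\begin{cases}
\alpha\sqrt\la\,(K_1-K_1^*)+\la L[\rho]&\text{in general},\\[2pt]
\frac32\la(K_2-K_2^*)+\la(K_3-K_3^*)+\la^2L[\rho']&\text{if }\alpha=0 .
\end{cases}
\end{equation}
The operator $B$ raises the degree by at most two.

Suppose that $X$ has the same form as $\rho$, with coefficients $O(n^j)$ and
$j\ge1$. For $F,G\in\cP_n$ we have
$\sum_x\|X_xF\|^2\lesssim n^{2j}\|F\|^2$ and
$\sum_x\|Db_xG\|^2\le4n\|G\|^2$. By the Cauchy--Schwarz inequality and
duality,
\begin{equation}\label{crude}
\|K[X]F\|+\|K[X]^*F\|\lesssim n^{j+1/2}\|F\|,\qquad F\in\cP_n .
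\end{equation}
We will only use degrees $n\lesssim\ell$.

\subsection{Diagonalization}

The operators $v_k=(2N)^{-1/2}\sum_xe^{-ikx}(a_x+e^{ik/2}b_x)$, $k\in\K$,
satisfy the canonical commutation relations, and $v_k^*1=u_k$. Moreover,
\begin{equation}\label{four-ab}
a_x=\frac1{\sqrt{2N}}\sum_{k\in\K}e^{ikx}v_k,\qquad
Db_x=\frac i{\sqrt{2N}}\sum_{k\in\K}\om(k)e^{ikx}v_k .
\end{equation}
It follows that
\[
L_0=-ic\sum_{k\in\K}\om(k)\,v_k^*v_k .
\]
We write $v_\bk=v_{k_1}\cdots v_{k_j}$. The normalized monomials $v_\bk^*1$
form an orthonormal basis $\{e\}$ of the polynomials, and
$L_0e=-ic\,\xi_e\,e$ with $\xi_e\in\R$.

The packet $\cE_\nu$ will be replaced by
\[
Q=\frac12\sum_{k\in\K}\nu(k)\,v_k^*v_{-k}^*1,\qquad L_0Q=0,\qquad
\|Q\|=|\nu|_2 .
\]
Let $\bar\nu=(2N)^{-1}\sum_k\nu(k)$, so that $\sqrt N|\bar\nu|\le|\nu|_2$.
Only the terms quadratic in a single $r_x$ differ, and
\[
\cE_\nu-Q=\frac{\bar\nu}2\sum_x\big(P_1^2-1-\sqrt2P_2\big)(r_x).
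\]
Since $P_1^2-1=(\gamma_2P_2+(\beta_1-\beta_0)P_1)/\gamma_1$, we obtain
\begin{equation}\label{EQ}
\|\cE_\nu-Q\|\lesssim(\la+|\alpha|\sqrt\la)\,|\nu|_2 .
\end{equation}
Finally, \eqref{four-ab} and $v_kQ=\nu(k)v_{-k}^*1$ give
\begin{equation}\label{onQ}
\begin{gathered}
a_x^2Q=\bar\nu,\qquad a_xDb_xQ=0,\\
K[a^{j-1}]^*Q=\frac{-iN}{j\,(2N)^{j/2}}
\sum_{\bk\in\K^j,\ \bk\equiv0}W(\bk)\,v_\bk^*1\quad(j=3,4),\qquad
W(\bk)=\sum_{i}\om(k_i)\nu(k_i).
\end{gathered}
\end{equation}

\section{Long time stability: the quartic chain}\label{s5}

\subsection{A singular localization}

Let $z=h+i\eta$ with $\eta\in\R$, and set $R_0=(z-L_0)^{-1}$ and
$R=(z-L)^{-1}$. The operator $R_0$ divides by the phase at distance more than
$h$ from a resonance, and is truncated at smaller distances. It plays the role
of the cut-off in \cite{LZ}. We use the norms
\[
\|F\|_\pm=\big\||z-L_0|^{\pm1/2}F\big\| .
\]
They are dual to each other on every $\cP_n$, and
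\begin{equation}\label{norms}
\|R_0F\|_+=\|F\|_-,\qquad\|F\|\le h^{-1/2}\|F\|_+,\qquad
\|F\|_-\le h^{-1/2}\|F\| .
\end{equation}

For a basis vector $e$, let $E_e=-\xi_e-\eta/c$ and
\[
T_j(F;q,e)^2=\sum_{\bk\in\K^j,\ \bk\equiv q}
\big(h+|\om(\bk)-E_e|\big)\,|\ip e{v_\bk F}|^2 .
\]
The vector $v_\bk^*e$ is an eigenvector of $|z-L_0|$, with eigenvalue
comparable to $h+|\om(\bk)-E_e|$. Also,
$\sum_{\bk\in\K^j}\|v_\bk G\|^2\le n^j\|G\|^2$ on $\cP_n$. Taking
$G=|z-L_0|^{1/2}F$, we get
\begin{equation}\label{T}
\sum_{q,e}T_j(F;q,e)^2\lesssim n^j\|F\|_+^2,\qquad F\in\cP_n,
\end{equation}
where $q$ runs over $\frac{2\pi}N\Z/2\pi\Z$.

\begin{prop}\label{vertex}
Assume \eqref{hN}. For $F,G\in\cP_n$, uniformly in $\eta$,
\begin{align}
\|K_3F\|&\lesssim n^2\ell\,\|F\|_+,\label{K3}\\
|\ip G{K_2F}|&\lesssim n^2h^{-1/2}\|G\|_+\|F\|_+ .\label{K2}
\end{align}
\end{prop}

\begin{proof}
Summation by parts gives
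$\ip G{K_3F}=\sum_x\ip{b_xG}{(a_{x-1}^3-a_x^3)F}$. By Parseval's identity, the
Cauchy--Schwarz inequality, \eqref{Sc} and \eqref{T},
\begin{align*}
\sum_x\|(a_{x-1}^3-a_x^3)F\|^2
&=\frac1{8N^2}\sum_{q,e}\om(q)^2
 \Big|\sum_{\bk\in\K^3,\ \bk\equiv q}\ip e{v_\bk F}\Big|^2\\
&\lesssim\sum_{q,e}\om(q)^2S_3(q,E_e)\,T_3(F;q,e)^2
 \lesssim n^3\ell^2\|F\|_+^2 .
\end{align*}
Since $\sum_x\|b_xG\|^2\le n\|G\|^2$, this proves \eqref{K3}.

Next, $\ip G{K_2F}=\sum_x\ip{a_xDb_xG}{a_x^2F}$. Symmetrizing in the two wave
numbers of $a_xDb_x$ produces the factor $\om(\bk)/2$. Hence
\begin{align*}
|\ip G{K_2F}|&\le\frac1{8N}\sum_{q,e}
 \Big|\sum_{\bk\in\K^2,\ \bk\equiv q}\om(\bk)\ip e{v_\bk G}\Big|\,
 \Big|\sum_{\bk\in\K^2,\ \bk\equiv q}\ip e{v_\bk F}\Big|\\
&\lesssim\sum_{q,e}\big(S_2'(q,E_e)S_2(q,E_e)\big)^{1/2}\,
 T_2(G;q,e)\,T_2(F;q,e).
\end{align*}
The two sums are evaluated at the same point $(q,E_e)$. So \eqref{Sa} and
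\eqref{T} give \eqref{K2}.
\end{proof}

\subsection{Normal form reduction}

The next statement holds for every $\alpha$. Let $n=\lceil4\ell\rceil+1$.

\begin{prop}\label{NF}
Assume \eqref{hN}. Suppose that for some $\kappa\le e^{-1}$,
\begin{equation}\label{kappa}
|\ip G{BF}|\le\kappa\,\|G\|_+\|F\|_+\qquad\text{for all }F,G\in\cP_{2n+6}.
\end{equation}
Then for every $J\in\cP_4$,
\begin{equation}\label{res}
|\ip J{(R-R_0)J}|\le2\kappa\big(\|J\|_-^2+\|J\|^2\big).
\end{equation}
Moreover, for $0\le t\le1/h$,
\begin{equation}\label{time}
\Big\|\int_0^te^{s(L-i\eta)}J\,ds\Big\|^2
\lesssim h^{-1}\big(\|J\|_-^2+\|J\|^2\big).
\end{equation}
\end{prop}

\begin{proof}
Define $F_0=R_0J$ and $F_{j+1}=R_0BF_j$, so that $F_j\in\cP_{2j+4}$. By
\eqref{kappa}, duality and \eqref{norms}, we have
$\|F_j\|_+\le\kappa^j\|J\|_-$ for $j\le n$. Also
$(z-L)\sum_{j=0}^nF_j=J-BF_n$, and therefore
\[
(R-R_0)J=\sum_{j=1}^nF_j+RBF_n .
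\]
The sum contributes at most $2\kappa\|J\|_-^2$ to \eqref{res}.

Since $\mu$ is invariant, $\|R\|\le1/h$. By \eqref{B} and \eqref{crude},
$\|BF_n\|\le\|F_n\|$ for small $\la$. Hence
\[
|\ip J{RBF_n}|\le h^{-2}\kappa^n\|J\|^2\le\kappa\|J\|^2,
\]
because $\kappa^{n-1}\le\la^4\le h^2$. This proves \eqref{res}.

For real $\zeta$ and $t\le1/h$, we have
$|\int_0^te^{is\zeta}ds|^2\le5/(h^2+\zeta^2)$. By the spectral theorem, the
left side of \eqref{time} is at most $5h^{-1}\operatorname{Re}\ip J{RJ}$. We
conclude by \eqref{res} and $|\ip J{R_0J}|\le\|J\|_-^2$.
\end{proof}

\subsection{End of the proof of Theorem \ref{th1}}\label{end1}

Let $\alpha=0$ and $t_*=c_0\la^{-2}\ell^{-6}$, with $c_0>0$ a small constant.
For $1\le t\le t_*$ we choose $h=1/t$, so that \eqref{hN} holds. We use
Proposition \ref{vertex} for the first two terms of $B$, and \eqref{crude} for
the third. Together with \eqref{norms}, this gives \eqref{kappa} for all
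$\eta$, with
\begin{equation}\label{kap1}
\kappa=C\la\,t^{1/2}\ell^3\le e^{-1}.
\end{equation}

We have $K_3Q=0$, and $K_2^*Q=0$ by \eqref{onQ}. Let
$G_0=\sum_x(a_x^*)^21$, which has norm $\sqrt{2N}$. Since
$[L_0,a_x^*]=c(Db_x)^*$, formula \eqref{onQ} gives
$K_2Q=\bar\nu L_0G_0/(2c)$. Therefore $Q'=Q-3\la\bar\nu G_0/(4c)$ satisfies
\[
\|LQ'-\la J\|\lesssim\la^2|\nu|_2,\qquad J=-K_3^*Q .
\]
Integrating in time and using \eqref{EQ}, we find
\begin{equation}\label{duh}
\Big\|\cE_\nu(t)-\cE_\nu(0)-\la\int_0^te^{sL}J\,ds\Big\|
\lesssim(\la+\la^2t)\,|\nu|_2 .
\end{equation}
By \eqref{crude} and the dual form of \eqref{K3},
\begin{equation}\label{Jb}
\|J\|\lesssim|\nu|_2,\qquad\sup_\eta\|J\|_-\lesssim\ell\,|\nu|_2 .
\end{equation}
So \eqref{time}, with $\eta=0$, yields
\[
\|\cE_\nu(t)-\cE_\nu(0)\|\lesssim\la\,t^{1/2}\ell\,|\nu|_2,\qquad1\le t\le t_* .
\]
For $t>t_*$, divide $[0,t]$ into at most $2t/t_*$ equal intervals of length
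between $t_*/2$ and $t_*$. By invariance of $\mu$, the increment is
$\lesssim\la t\,t_*^{-1/2}\ell|\nu|_2\lesssim\la^2t\,\ell^4|\nu|_2$. This
proves \eqref{main1}.

The operators $K_2$, $K_2^*$ and $K_3$ vanish on $\cP_1$. Hence
\[
(L+ic\om(k))u_k=-\la K_3^*u_k+\la^2L[\rho']u_k .
\]
The same argument, with $J=-K_3^*u_k$ and $\eta=-c\om(k)$, proves
\eqref{main2}.\qed

\section{Long time stability: the general chain}\label{s6}

When $\alpha\ne0$, the perturbation has size $\sqrt\la$, and the normal form
is under control only for $h$ slightly larger than $\la$. We compensate by
first correcting the packet, as in \cite{MBC}, so that its time derivative is
$O(\la)$. In this section $\eta=0$ and $h=C_0\la\ell^4$, with $C_0$ a large
constant. Condition \eqref{hN} holds because $N\ge1/\la$.

\subsection{Localization of the cubic interaction}

For $F,G\in\cP_n$, we argue as for \eqref{K2}, now using \eqref{Sb}:
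\begin{align*}
|\ip G{K_1F}|&\lesssim N^{-1/2}\sum_{q,e}
 \Big|\sum_{k\equiv q}\om(k)\ip e{v_kG}\Big|\,
 \Big|\sum_{\bk\in\K^2,\ \bk\equiv q}\ip e{v_\bk F}\Big|\\
&\lesssim(\ell/h)^{1/2}\sum_{q,e}T_1(G;q,e)\,T_2(F;q,e)
 \lesssim n^{3/2}(\ell/h)^{1/2}\|G\|_+\|F\|_+ .
\end{align*}
Bounding $L[\rho]$ by \eqref{crude}, we obtain \eqref{kappa} with
$\kappa=C((\la/h)^{1/2}+\la/h)\ell^2$. This is at most $e^{-1}$ if $C_0$ is
large. So Proposition \ref{NF} applies.

\subsection{The corrected packet}

We call a polynomial \emph{regular of degree $j$} if it has the form
\[
F=N^{1-j/2}\sum_{\bk\in\K^j,\ \bk\equiv0}f(\bk)\,v_\bk^*1,
\]
with $f$ symmetric and bounded uniformly in $N$ and $\la$. In that case
\begin{equation}\label{reg}
\|F\|^2\lesssim N,\qquad
\|F\|_-^2\lesssim N^{2-j}\sum_{\bk\equiv0}\frac{|f(\bk)|^2}{h+|\om(\bk)|}.
\end{equation}

\begin{prop}\label{corr}
There are polynomials $Q_3,J\in\cP_4$ such that
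\[
\|L(Q+\sqrt\la\,Q_3)-\la J\|\lesssim\la^{3/2}\sqrt N,\qquad
\|Q_3\|+\|J\|\lesssim\sqrt N,\qquad\|J\|_-^2\lesssim N\ell^3 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the corrector.} The function
$g(\theta)=2\sin\theta\,\nu(2\theta)$ is smooth and odd. Thus
$g=\sum_{m\ge1}g_m\sin m\theta$ with $\sum m^3|g_m|<\infty$. If
$\theta_1+\theta_2+\theta_3=0$, then
\[
\Big|\sum_i\sin m\theta_i\Big|=4\prod_i|\sin(m\theta_i/2)|
\le m^3\Big|\sum_i\sin\theta_i\Big| .
\]
The case $\sum\theta_i=\pi$ reduces to this one by adding $\pi$ to each angle.
Hence $|W(\bk)|\lesssim|\om(\bk)|$ for all triples $\bk\equiv0$. By
\eqref{onQ}, there is a unique $Q_3\perp\ker L_0$, regular of degree $3$, such
that $L_0Q_3=\alpha K_1^*Q$. Also $K_1Q=\bar\nu\sum_x(Db_x)^*1=0$. Therefore
\[
L(Q+\sqrt\la\,Q_3)=\la J+\la^{3/2}L[\rho]Q_3,\qquad
J=\alpha(K_1-K_1^*)Q_3+L[\rho]Q .
\]
The first two estimates follow from \eqref{crude} and \eqref{reg}.

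\emph{Step 2: the components of $J$ are regular.} By \eqref{four-ab},
$K_1^*Q_3$ is regular of degree $4$: the contracted wave number is determined
modulo $2\pi$ by the others. Likewise $K_1Q_3$ is regular of degree $2$: its
coefficients involve one free sum over $\K$, with a factor $1/N$.

Since $\nu$ is smooth, $Q$ is the sum of the translates of a polynomial whose
coefficients, in the monomials in $a_x^*$ and $b_x^*$, are absolutely summable
uniformly in $N$. The operator $(Db_x)^*\rho_x$ and its adjoint act only on
the sites $x$ and $x+1$. They annihilate every monomial that involves neither
site. So $L[\rho]Q$ has the same summability property. By \eqref{four-ab}, its
homogeneous components are regular.

Thus $J=J_2+J_4+J_{\rm odd}$, where $J_j$ is regular of degree $j$ and
$J_{\rm odd}$ collects the odd degrees.

\emph{Step 3: the bound on $\|J\|_-$.} The part $J_{\rm odd}$ comes only from
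the entries $\rho_{n-2,n}$. By Lemma \ref{site} and \eqref{crude},
$\|J_{\rm odd}\|_-^2\lesssim\la N/h\le N$. By \eqref{reg}, Lemma \ref{four}
and the comparison of sums with integrals, $\|J_4\|_-^2\lesssim N\ell^3$.

For $J_2$, let $\Theta$ be the unitary involution induced by the substitution
$(r_x,p_x)\mapsto(r_{-x-1},p_{-x})$. It sends $Db_x$ to $-Db_{-x-1}$, so it
anticommutes with every $K[X]$ and $K[X]^*$. Moreover,
$\Theta v_k^*\Theta=e^{-ik}v_{-k}^*$, so $\Theta$ fixes every vector
$v_k^*v_{-k}^*1$. Hence $\Theta Q=Q$, $\Theta Q_3=Q_3$ and $\Theta J=-J$. In
particular, $J$ is orthogonal to all the $v_k^*v_{-k}^*1$. The remaining pairs
with $\bk\equiv0$ are $(k,2\pi-k)$, for which $\om(\bk)=2\om(k)$. By
\eqref{reg},
\[
\|J_2\|_-^2\lesssim\sum_{k\in\K}\frac1{h+|\om(k)|}\lesssim N\ell .\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{th2}}

Divide $[0,t]$ into at most $1+ht$ intervals of length at most $1/h$. By
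\eqref{time} and Proposition \ref{corr},
\[
\Big\|\int_0^te^{sL}J\,ds\Big\|\lesssim(1+ht)\,(N\ell^3/h)^{1/2}.
\]
Using \eqref{EQ} and Proposition \ref{corr} again, we obtain
\[
N^{-1/2}\|\cE_\nu(t)-\cE_\nu(0)\|
\lesssim\sqrt\la+\la^{3/2}t+\la(1+ht)(\ell^3/h)^{1/2}
\lesssim\sqrt\la+\la^{3/2}t\,\ell^{7/2}.
\]
This proves Theorem \ref{th2}.\qed

\section{Application: the kinetic rate}\label{s7}

\subsection{Setting and main result}

Let $\alpha=0$. Let $\nu\in C^1([0,2\pi])$ be real, and extend it to an even
function on $\R/4\pi\Z$. Then $g(\theta)=2\sin\theta\,\nu(2\theta)$ is odd and
$C^1$ on the circle, and $W=\sum_{i=1}^4g(\theta_i)$. Define
\[
\mathcal D(\nu)=\frac3{16\pi^2}\int_{\cC_\pi}W^2\,\delta(\Omega)\,d\theta .
\]
The integral makes sense by Lemma \ref{four}. It runs over the nontrivial
four-phonon collisions. Up to normalization, it is the quadratic form of the
linearized collision operator of \cite{Per,LS1}, evaluated at $\om\nu$.

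\begin{theo}\label{th3}
Let $\la\to0$ and $t\to\infty$ in such a way that $\la^2t\,\ell^{10}\to0$.
Then, uniformly in $N\ge\la^{-2}$,
\[
\frac{\|\cE_\nu(t)-\cE_\nu(0)\|^2}{N\la^2t}\longrightarrow\mathcal D(\nu).
\]
Moreover, $\mathcal D(\nu)>0$ unless $\nu$ is constant.
\end{theo}

For a nonconstant $\nu$, the relative mean square change is thus of exact
order $\la^{2-\gamma}$ at $t=\la^{-\gamma}$, for every $0<\gamma<2$. At
$t=\la^{-2}\ell^{-11}$ it is of order $\ell^{-11}$, which exceeds every
positive power of $\la$.

\subsection{Reduction to the harmonic dynamics}

Let $J=-K_3^*Q$ and $h=1/t$, as in Section \ref{end1}. Set
\[
Y=\Big\|\int_0^te^{sL}J\,ds\Big\|^2,\qquad
Y_0=\Big\|\int_0^te^{sL_0}J\,ds\Big\|^2 .
\]
By Laplace inversion,
\[
Y=2\operatorname{Re}\int_0^t(t-s)\ip J{e^{sL}J}\,ds
=\frac1\pi\operatorname{Re}\int_\R\frac{e^{zt}}{z^2}\,\ip J{RJ}\,d\eta,
\qquad z=h+i\eta .
\]
The same formula holds for $Y_0$ with $R_0$. Since
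$\int|z|^{-2}d\eta=\pi t$, the estimates \eqref{res}, \eqref{kap1} and
\eqref{Jb} give
\[
\frac{|Y-Y_0|}{Nt}\lesssim\la\,t^{1/2}\ell^5\longrightarrow0 .
\]
The right side of \eqref{duh} is $o(\la\sqrt{Nt})$. It therefore remains to
show that $Y_0/(Nt)\to\mathcal D(\nu)$.

\subsection{Proof of Theorem \ref{th3}}

By \eqref{onQ}, $J=\frac i{16N}\sum_{\bk\equiv0}W(\bk)v_\bk^*1$. Since $W$ is
symmetric,
\[
\frac{Y_0}N=\frac{4!}{16^2N^3}\sum_{\bk\in\K^4,\ \bk\equiv0}
W(\bk)^2\,\Gamma_t(\om(\bk)),\qquad
\Gamma_t(\Omega)=\frac{4\sin^2(ct\Omega/2)}{c^2\Omega^2}.
\]
The gradient of $W^2\Gamma_t(\Omega)$ is $O(t/(t^{-2}+\Omega^2))$, and this
bound changes by a bounded factor on cells of size $1/N$. By Lemma \ref{four},
replacing the sum by an integral costs $O(t^2\ell^2/N)=o(t)$. The angles lie
on a lattice of mesh $\pi/N$, so
\[
\frac{Y_0}{Nt}=\frac3{32\pi^3}\int_\cC W^2\,\frac{\Gamma_t(\Omega)}t\,d\theta+o(1).
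\]

On $\cC_0$ the interaction is partially transparent. Indeed, $g$ is odd and
Lipschitz, and $\theta_3+\theta_4=-(\theta_1+\theta_2)$. Hence
$|W|\lesssim|\sin((\theta_1+\theta_2)/2)|$, and likewise for the other two
pairings. By \eqref{prod},
\[
|W|\lesssim|\Omega|^{1/3}\qquad\text{on }\cC_0 .
\]
Lemma \ref{four} and a dyadic decomposition in $|\Omega|$ show that $\cC_0$
contributes $O(t^{-2/3}\log^2t)=o(1)$.

On $\cC_\pi$, zero is a regular value of $\Omega$. So the image of
$W^2d\theta$ under $\Omega$ has a continuous density near $0$. The function
$\Gamma_t/t$ is a Fej\'er kernel of mass $2\pi/c$, and $c\to1$. Hence the
contribution of $\cC_\pi$ tends to $\mathcal D(\nu)$.

Finally, suppose that $\mathcal D(\nu)=0$. Then $W$ vanishes on the smooth
surface $\cC_\pi\cap\{\Omega=0\}$. This surface contains the point
$(\theta,-\theta,\pi,0)$ for every $\theta$. At that point there are Lagrange
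multipliers $A,A'$ such that
\[
g'(\theta_i)=A\cos\theta_i+A',\qquad i=1,\dots,4 .
\]
The equations for $i=3,4$ show that $A$ and $A'$ do not depend on $\theta$.
Thus $g'(\theta)=A\cos\theta+A'$ for all $\theta$. Since $g$ is periodic and
odd, $g=A\sin\theta$, and $\nu$ is constant. (This agrees with the
classification of collisional invariants in \cite{LS1}.)\qed

\end{document}
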